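\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Lap}{\operatorname{Lap}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sT}{{\mathcal T}}
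\newcommand{\oo}{{\mathfrak o}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\N}{{\mathbb N}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}

\begin{document}

\title[Irregular Connections and Wild Sheaves]{Irregular Connections as Wildly Ramified Sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An integrable connection with arbitrary irregular singularities on a smooth complex variety is shown to specialize, for almost all $p$, to a wildly ramified $\ell$-adic sheaf in characteristic $p$. Its Stokes structure becomes a deformation of the tame sheaf given by its monodromy. The construction is fully faithful, commutes with tensor products and inverse images, and turns exponential factors into Artin-Schreier characters. Stokes structures with $\ell$-adic coefficients are shown to be independent of the topology of $\C$. On a curve, de Rham cohomology and semisimple differential Galois groups are recovered from the sheaf.
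\end{abstract}
\maketitle

\begin{quote}In Wildness is the preservation of the World.\\
\\
Walking\\
Henry David Thoreau
\end{quote}

\section{Introduction}

Connections with regular singular points are tied to tamely ramified sheaves by a chain of theorems. A regular connection on a smooth complex variety $U$ is the same thing as a local system $L$. The monodromy of $L$ is defined over a finitely generated ring, which may be embedded in a ring of $\ell$-adic integers. The Riemann existence theorem then makes $L$ into an \'etale sheaf, and Grothendieck's specialization theorem carries it to a tame sheaf in almost every characteristic. The connection need not come from geometry.

For irregular connections and wild sheaves one has instead a list of parallel statements. The function $\exp(f)$ behaves like the Artin-Schreier sheaf $\sL_\psi(f)$, irregularity like the Swan conductor, and the Laplace transform like Deligne's Fourier transform \cite{DMR}, \cite{K2}. Bloch and Esnault began \cite{BE} by asking what lies behind this resemblance. Their conjecture on Gau\ss-Manin determinants led to a theory of $\epsilon$-factors for connections \cite{BBE}, \cite{Be}, parallel to that of Deligne and Laumon \cite{L2}. Actual comparisons, as far as we know, have been confined to connections given by a recipe which can be repeated in characteristic $p$. These include Fourier transforms of regular connections \cite[Ch.~14]{K2}, exponential motives \cite{FJ}, and various rigid connections (see \cite{XY} for recent work). For a connection with arbitrary Stokes matrices no such recipe is available.

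We will construct the $\ell$-adic sheaf for every integrable connection, in every dimension. Let $k=\overline{\F}_p$ with $p$ large. The monodromy $L$ of the connection already gives a tame sheaf on $U_k$. When $U_k$ is not proper, this sheaf has many lisse deformations over a small parameter $\tau$. For example, $\sL_\psi(\tau f)$ is a deformation of the constant sheaf. The main result, theorem \ref{main}, is a construction
\begin{equation}\label{intro1}
\{\text{Stokes structures on }L\}\longrightarrow\{\text{deformations of }L\text{ in characteristic }p\}.
\end{equation}
It is fully faithful and compatible with tensor products and inverse images. An exponential factor $\exp(q)$ of the connection becomes a character $\sL_\psi(\tau q)$ of wild inertia on the generic fibre. Along the way we prove a Riemann existence theorem: Stokes structures with $\ell$-adic coefficients depend only on the scheme $U$ (theorem \ref{conj}). On a curve, the wild sheaf has the same cohomology as the connection, and its monodromy group is the differential Galois group when the latter is semisimple (section 7).

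The idea is that $\exp(\tau q(x))$ and $\sL_\psi(\tau q(x))$ are the Laplace and Fourier transforms of one and the same tame object, the graph $t=q(x)$. Modulo $\ell^n$, any Stokes structure returns to itself after its exponential factors have been rotated finitely many times. This allows us to write it, near each point $y$ at infinity, as the Laplace transform of an algebraically constructible sheaf $F$ in one more variable $t$. We reduce $F$ modulo $p$ and take its Fourier transform $\hat F$. The sheaves $F$ need not glue. However,
\begin{equation}\label{intro2}
\{\text{sections of }\hat F\text{ near }(y,0)\}=\{\text{sections of }F\text{ near }(y,\infty)\},
\end{equation}
and over $\C$ the right side is the space of horizontal sections of moderate growth. It follows that the $\hat F$ glue along $\tau=0$.

Some limits of the result should be stated. The excluded primes depend on the connection, as they do in the tame case. We do not describe the image of \eqref{intro1}, and we compare cohomology only on curves.

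Several of the tools are borrowed. The description of Stokes data of exponential type by sheaves on the line with no cohomology goes back to Malgrange \cite{Ma} and Katzarkov, Kontsevich and Pantev \cite{KKP}; see also \cite{YZ}, \cite{S2}. Convolution of such sheaves is taken from \cite{K2}, \cite{KS}, \cite{FJ}. Rescaling of exponential factors is used by Mochizuki \cite{Mo}, and local constancy of Stokes data in families is well known \cite{Mo}, \cite{Bo}, \cite{PT}. We reprove what we need of this, since our coefficients are not fields. When $U$ is a point, \eqref{intro2} is part of Laumon's local Fourier transform \cite{L2}. The passage to characteristic $p$ follows \cite[6.1]{BBD}, and the gluing is a form of formal patching \cite{HS}. A different \'etale counterpart of irregular singularities, on $p$-adic analytic curves, was studied by Ramero \cite{Ra}.

\section{The Theorem}

Let $U$ be a smooth, connected, quasi-projective complex variety. A compactification of $U$ will mean a smooth projective $X\supset U$ such that $D=X-U$ has strict normal crossings. We stratify $X$ by the intersections of the components of $D$. Let $\tilde X\to X(\C)$ be the real oriented blowup of these components. Its fibre over $y$ is a torus $T_y$. Local systems have stalks free of finite rank over a local ring $\Lambda$, and we identify local systems on $U(\C)$ and on $\tilde X$.

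Let $\theta\in T_y$, and let $z_1\cdots z_s=0$ define $D$ at $y$. An \emph{exponent} at $\theta$ is a branch near $\theta$ of a function on a Kummer covering $z_i=w_i^e$ of an \'etale neighborhood of $y$, regular over $U$. Write $q\le_\theta q'$ if $\re(q-q')$ is bounded above near $\theta$. A \emph{splitting} of a local system $L$ is a decomposition $L=\bigoplus L_q$ near $\theta$, indexed by finitely many exponents. A map $L\to L'$ is \emph{compatible} with two splittings at $\theta$ if its component $L_q\to L'_{q'}$ vanishes unless $q'\le_\theta q$.

\begin{defn}
A \emph{Stokes structure} on $L$ is a maximal atlas of splittings on $\tilde X$ such that the identity is compatible with any two of them on their overlap. A morphism is a map of local systems which is everywhere compatible. A finite, Galois stable set $Q$ of exponents on a Kummer covering is \emph{good at} $y$ if for $q\neq q'$ in $Q$
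\begin{equation}\label{good}
q-q'=(\text{unit})\cdot w_1^{-m_1}\cdots w_s^{-m_s},\qquad 0\ne m\in\N^s.
\end{equation}
The Stokes structure is \emph{good} if over a neighborhood of each $y$ it has an atlas indexed by one set $Q$, good at $y$.
\end{defn}

Tensor products, duals and inverse images are defined in the evident way. A section of $L$ is \emph{moderate} if it is a morphism from the constant sheaf with exponent $0$. We write $\St(U,\Lambda)$ for the category of local systems with a Stokes structure which is good on some compactification. Structures which agree on a larger compactification are identified.

The irregular Riemann-Hilbert correspondence says that $\St(U,\C)$ is equivalent to the category of algebraic integrable connections on $U$, compatibly with these operations. The connection $d-dq$ has exponent $q$. For curves this is due to Deligne and Malgrange \cite{Ma}. In general it combines the existence of good formal structures after blowup \cite{Ke}, \cite{Mo} with the classification of good connections \cite{Mo}, \cite{S1}. Exponents are usually allowed to be formal series, but they can be chosen algebraic. Indeed, let $P_i$ retain the terms of a series which have a pole along $w_i=0$. Then $P_iq$ is algebraic by the Levelt-Turrittin theorem at the generic point of that divisor, the $P_j$ preserve algebraic series, and we may replace $q$ by $q-\prod_i(1-P_i)q$.

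Fix a complete discrete valuation ring $\oo$ of characteristic $0$, with uniformizer $\varpi$, residue field $\overline{\F}_\ell$ and fraction field $E$. Since $\oo$ embeds in $\C$ and goodness concerns only the exponents, the categories $\St(U,\oo)$ are stable under tensor products and inverse images. Conversely, $\tilde X$ is compact, so an object of $\St(U,\C)$ is given by finitely many transition matrices. For almost all $\ell$, the ring generated by their entries embeds in some $\oo$. Thus every connection gives objects of $\St(U,\oo)$.

By a \emph{place} $v$ we mean a valuation ring $V$ of the field $\C$ with residue field $k=\overline{\F}_p$, $p\ne\ell$, together with a nontrivial character $\psi:\F_p\to\oo^\times$. A statement holds for \emph{almost all} $v$ if there is a finitely generated ring $A\subset\C$ such that it holds whenever $A\subset V$. Every homomorphism $A\to\overline{\F}_p$ comes from a place, so all large $p$ occur. Varieties and constructible sheaves over $\C$ extend to $V$ for almost all $v$, and any two extensions obtained by spreading out agree for almost all $v$.

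If $L$ is a local system of $\oo$-modules, the monodromy group of $L/\varpi^n$ is an extension of that of $L/\varpi$, which is finite, by an $\ell$-group. So for almost all $v$, $L$ extends to a lisse sheaf on $U_V$ \cite[XIII]{SGA1}. Let $L_v$ be its restriction to $U_k$. Let $\bar K$ be an algebraic closure of $K=k((\tau))$, let $S$ be the spectrum of its valuation ring, and put $U_S=U_k\times_kS$. A \emph{deformation} of $L_v$ is a lisse $\oo$-sheaf on $U_S$ with closed fibre identified with $L_v$. As $U_S$ is connected, a map between closed fibres has at most one extension. We call two deformations equal if the identity extends.

\begin{thm}\label{main}
To each $M\in\St(U,\oo)$, with local system $L$, one can attach for almost all $v$ a deformation $M_v$ of $L_v$. Given $M$, $M'$, $f$ and $g$ as below, the following hold for almost all $v$.
\begin{enumerate}
\item[(i)] A map $L\to L'$ is a morphism $M\to M'$ if and only if it extends to $M_v\to M_v'$. This gives
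$$\Hom(M,M')=\Hom_{U_{\bar K}}(M_v,M'_v).$$
\item[(ii)] One has $(M\otimes M')_v=M_v\otimes M'_v$ and $(M^\vee)_v=M_v^\vee$. For a morphism $f:U'\to U$, one has $(f^*M)_v=f^*M_v$.
\item[(iii)] If $M$ has the single exponent $g$, a regular function on $U$, then $M_v=L_v\otimes\sL_\psi(\tau g)$.
\item[(iv)] Let $M$ be good on $X$, and let $Z$ be a component of $D$. Let $\bigoplus_{q\in Q}\gr_qL$ be the associated graded local system, on a Kummer covering near a general point of $Z$. On this covering, the inertia group at the generic point of $Z_{\bar K}$ acts on $M_v$ as on
$$\bigoplus_{q\in Q}\sL_\psi(\tau q)\otimes\sT_q,$$
where $\sT_q$ is tame and has the same monodromy about $Z$ as $\gr_qL$.
\end{enumerate}
\end{thm}

In (iv), tame inertia is given the generator defined by the roots of unity $\exp(2\pi i/m)\in V$. The functor is exact, since it is so on closed fibres.

An automorphism $\gamma$ of the field $\C$ transports lisse sheaves $L$ on $U$ to lisse sheaves $L^\gamma$ on the conjugate variety $U^\gamma$. It does not act on $\tilde X$ or respect the orders $\le_\theta$. Nevertheless we have

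\begin{thm}\label{conj}
The functor $L\mapsto L^\gamma$ lifts to a tensor equivalence $\St(U,\oo)\cong\St(U^\gamma,\oo)$, which takes exponents $q$ to $q^\gamma$.
\end{thm}

Our constructions on Kummer coverings will be canonical, so they descend over $U$. We usually omit the covering from the notation, and regard a good set $Q$ as a subscheme of $\A^1_U$, finite and \'etale over $U$ near $y$.

\section{Rotation}

In this section we replace the exponents $q$ by $e^{i\phi}q$. Let $T$ be a manifold with corners and $Q$ a finite set. Suppose given continuous maps $a_{qq'}=-a_{q'q}:T\to S^1$ for $q\neq q'$. Write $q<q'$ at the points where $\re a_{qq'}<0$, and assume this relation is transitive. Let $\Fil(T)$ be the category of local systems with an atlas of local $Q$-gradings, such that at each point the submodules $\bigoplus_{q'\le q}L_{q'}$ do not depend on the chart. Morphisms are the maps which preserve these submodules. A map which does so at one point does so nearby.

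\begin{lem}\label{const}
Let $T=S^1\times B$, and suppose each $a_{qq'}$ is a covering map on each circle $S^1\times\{b\}$. Then $B_0\mapsto\Fil(S^1\times B_0)$ is a locally constant stack on $B$, with stalks $\Fil(S^1\times\{b\})$. In particular, restriction along a homotopy equivalence $B'\to B$ is an equivalence.
\end{lem}
\begin{proof}
Call a point a tie for the pair $q,q'$ if $\re a_{qq'}=0$ there. Cut $S^1\times\{b\}$ into closed arcs whose end points are not ties, and on which the argument of each $a_{qq'}$ varies by less than $\pi$. The same holds for all $b'$ in a contractible neighborhood $B_0$ of $b$. Each pair then has at most one tie on each arc.

We claim any object is graded on each arc of $S^1\times\{b'\}$. Suppose a grading has been found to the left of a tie $s$, and take a chart at $s$. Just to the left of $s$ the two gradings split the same flag, so they differ by a unipotent triangular block matrix $g$. Factor $g=g_1g_2$, where $g_1$ involves only the pairs tied at $s$ and $g_2$ only the others. The pairs tied at $s$ have no other tie on the arc, so $g_1$ preserves the filtration everywhere to the left of $s$. After applying $g_1$, our grading is also a chart at $s$. This proves the claim.

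Thus an object on $S^1\times\{b'\}$ is given by a graded module for each arc and a filtered isomorphism at each end point. A morphism is given by matching maps on the arcs, filtered at both ends. This description is independent of $b'$, and it defines objects on $S^1\times B_0$ with the same morphisms. By compactness of the circle, any object on $S^1\times B_0$ is isomorphic to one of these near each fibre. Hence the sheaves of morphisms are locally constant on $B_0$, and the lemma follows.
\end{proof}

Let $Q$ be good at $y$, and let $W$ be a small polydisc about $y$. By \eqref{good}, the functions
\begin{equation}\label{order}
a_{qq'}=e^{i\phi}\,\frac{q-q'}{|q-q'|}
\end{equation}
extend continuously to $\tilde W\times\R$.

\begin{lem}\label{rot}
For $y'\in W$ in the stratum of $y$, and any $\phi$, restriction from $\Fil(\tilde W\times\R)$ or $\Fil(\tilde W\times\{\phi\})$ to $\Fil(T_{y'}\times\{\phi\})$ is an equivalence. So is restriction from $\Fil(T_{y'}\times\R)$.
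\end{lem}
\begin{proof}
If $y\in U$, then $Q$ has one element and there is nothing to prove. Otherwise rotate $w_1,\dotsc,w_s$ simultaneously. Along the orbits the argument of $a_{qq'}$ has derivative close to $-\sum m_i\neq0$, so lemma \ref{const} applies.
\end{proof}

On $T_y\times\{0\}$ the order \eqref{order} is the order $\le_\theta$. So the germ at $y$ of a Stokes structure indexed by $Q$ is the same as an object of $\Fil(T_y\times\{0\})$. By the lemma, a good Stokes structure $M$ on $L$ lies in a unique family $M_\phi$ of Stokes structures on $L$, with exponents $e^{i\phi}q$. The local families agree on overlaps, by uniqueness.

\begin{lem}\label{rigid}
The set of points over which two good Stokes structures on $L$ agree is open, and is a union of connected components of strata.
\end{lem}
\begin{proof}
Openness is clear. Suppose they agree over a point $y'$ close to $y$ in the same stratum. Their exponents agree modulo functions regular at $y'$, hence modulo functions regular at $y$. By lemma \ref{rot} the identity of $L$, being an isomorphism on $T_{y'}$, is one on $T_y$.
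\end{proof}

We say $N\geq1$ is a \emph{period} of $M$ if $M_{2\pi N}=M$, as Stokes structures on $L$.

\begin{lem}\label{period}
Let $M$ be good, with coefficients in $\oo$. Then $M/\varpi^n$ has a period of the form $N_n=N_1\ell^{a_n}$, with $0=a_1\le a_2\le\dotsb$.
\end{lem}
\begin{proof}
Finitely many polydiscs $W$ cover $X$, so it suffices to work on one torus $T_y$. Triangulate it so that the order is constant on each open simplex $c$. Fix the ranks of the graded pieces. On $c$, the possible filtrations of $L$ form a homogeneous space $GL_r/P_c$, where $P_c$ is the smooth group of block matrices allowed by the order. A structure on $T_y$ is a family of points of these spaces, compatible with incidence of simplices. Hence there is an $\oo$-scheme of finite type whose points in a local $\oo$-algebra $\Lambda$ are the structures on $L\otimes\Lambda$. Rotation by $2\pi$ is a bijection on these points, functorial in $\Lambda$.

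The point $M/\varpi$ is defined over a finite field, and rotation permutes the finitely many structures defined over that field. So a power of it fixes this point and acts on its complete local ring. A further power is trivial on the cotangent space, because $GL_h(\overline{\F}_\ell)$ is a torsion group. This power has $\ell$-power order modulo each power of the maximal ideal.
\end{proof}

\section{Sheaves on the Affine Line}

From now on $\Lambda=\oo/\varpi^n$. Any finite collection of constructible sheaves and maps is defined over a finite subring of $\Lambda$. Let $B$ be smooth over $\C$ or over $V$, and let $\pi:\A^1_B\to B$ be the line with coordinate $t$. We abbreviate universally locally acyclic to ULA.

\begin{defn}
$\sE(B)$ is the category of constructible sheaves $F$ of flat $\Lambda$-modules on $\A^1_B$ which are ULA over $B$, are lisse outside a closed subscheme finite over $B$, and satisfy $R\pi_*F=0$. We put $H(F)=R^1\pi_!F$.
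\end{defn}

The generic points of $B$ have characteristic $0$, so $F$ is tame along $t=\infty$ by Abhyankar's lemma \cite[XIII 5.5]{SGA1}. Thus $R\pi_*F$ commutes with base change and $H(F)$ is lisse \cite[Appendice]{Fin}. On each fibre, $F$ has no sections with finite support. When $B$ lies over $V$, local acyclicity and the fact that $\C$ is algebraically closed give
\begin{equation}\label{ext}
F=RJ_*J^*F,
\end{equation}
where $J$ is the inclusion of the fibre over $\C$. In particular, morphisms extend uniquely from $\C$ to $V$.

Let $a:\A^2_B\to\A^1_B$ be addition, and put $F*F'=R^1a_*(F\boxtimes F')$. Signs are fixed by treating $F[1]$ as the basic object.

\begin{lem}\label{conv}
The operation $*$ makes $\sE(B)$ a tensor category, compatibly with base change and reduction of coefficients. One has $R^ia_*(F\boxtimes F')=0$ for $i\ne1$. The cohomology sheaves of the cone of $Ra_!(F\boxtimes F')\to Ra_*(F\boxtimes F')$ come from $B$.
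\end{lem}
\begin{proof}
In coordinates $(u,t)$ with $a=t$, the sheaf is $F(u)\otimes F'(t-u)$. It is lisse near $u=\infty$, and tame there. So $Ra_*$ commutes with base change and is ULA over $B$. The cone has lisse cohomology on $\A^1_B$, which is tame at infinity and so comes from $B$. If $t$ is not the sum of a singular point of $F$ and one of $F'$, then at each point of the fibre one factor is lisse. So $Ra_*$ is lisse at such $t$.

Take a complex point of $B$, and $t$ large. The $u$-line is the union of two half planes, each containing the singular points of just one factor. The sheaf is acyclic on both. So $H^0=0$, and Mayer-Vietoris gives
\begin{equation}\label{MV}
H^0(\text{common strip},F(u)\otimes F'(t-u))\cong (F*F')_t.
\end{equation}
Now $R^0a_*$ embeds in a lisse sheaf by restriction to $u=\infty$, so it vanishes. Also $R^ia_*=0$ for $i>1$, the fibres being affine lines. The same holds modulo $\varpi$, so $F*F'$ is flat. The K\"unneth formula gives $R\pi_*(F*F')=0$ and associativity. The unit is the extension by zero of $\Lambda$ from $\G_m$.
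\end{proof}

The K\"unneth map, followed by $Ra_!\to Ra_*$, gives an associative and commutative product $H(F)\otimes H(F')\to H(F*F')$.

Now let $B$ be complex. For $x\in B(\C)$, $\tau\in S^1$ and $\rho\in\R$, put
\begin{equation}\label{lap}
\Lap^{\le\rho}(F)_{x,\tau}=H^0(\{\re\tau t>\rho\},F_x)=H^1_{\{\re\tau t\le\rho\}}(\C,F_x).
\end{equation}
These modules increase with $\rho$. Their union is the stalk of a local system $\Lap(F)$ on $B(\C)\times S^1$, which is just $F$ near $t=\infty$. Since $R\pi_*F=0$, its invariants along $S^1$ are $H(F)$.

Fix $x$. Choose $\tau$ so that the rays $q+\R_{\geq0}\bar\tau$ from the singular points $q$ are disjoint. Let $\Psi=\Lap(F)_{x,\tau}$, and use the rays to view the stalks $F_q$ as submodules $\Psi_q\subset\Psi$. The cohomology of $F_x$ is that of the complex $\Psi\to\bigoplus\Psi/\Psi_q$. Its vanishing means that $\Psi=\bigoplus\Phi_q$, where $\Phi_q=\bigcap_{q'\ne q}\Psi_{q'}$. A section on a half plane is an element of $\Psi$ which lies in $\Psi_q$ for all $q$ in the half plane. Therefore
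\begin{equation}\label{split}
\Lap^{\le\rho}(F)_{x,\tau'}=\bigoplus_{\re\tau'q\le\rho}\Phi_q\qquad\text{for }|\arg(\tau'/\tau)|<\pi/2.
\end{equation}

\begin{lem}\label{tensor}
There is a filtered tensor isomorphism
$$\Lap(F)\otimes\Lap(F')\cong\Lap(F*F')$$
which extends the product on $H$.
\end{lem}
\begin{proof}
Use the cup product on the cohomology with supports in \eqref{lap}. It is filtered, and agrees with the product for compact supports. For large $\rho$ it is the map \eqref{MV}, so it is bijective. Let $r,r'$ be the generic ranks, and $d_q,d'_q$ the ranks of the $\Phi_q$ for $F,F'$. An Euler characteristic count shows that $(F*F')_t$ has rank $rr'-\sum_qd_qd'_{t-q}$. By \eqref{split}, corresponding steps of the two filtrations have the same length, so they coincide.
\end{proof}

We say $F$ is \emph{adapted} to a finite \'etale $Q\subset\A^1_B$ if it is lisse on $Q$ and on its complement.

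\begin{prop}\label{equiv}
Let $B$ be a complex manifold, and $Q$ a finite set of holomorphic functions with disjoint graphs. Order $Q$ on $B\times S^1$ by $\re\tau q$. Then $\Lap$ is an exact equivalence from flat sheaves adapted to $Q$ with no cohomology on the fibres to $\Fil(B\times S^1)$.
\end{prop}
\begin{proof}
The functor lands in $\Fil$ by \eqref{split}. Both sides are locally constant stacks on $B$, the second by lemma \ref{const}. So let $B$ be a point. After a rotation we may assume $\im q_1<\dots<\im q_m$.

On each of the half circles $\re\tau\ge0$ and $\re\tau\le0$, every pair has exactly one tie. So an object of $\Fil(S^1)$ has a grading on each, as in lemma \ref{const}. These gradings are unique and are preserved by morphisms. The object amounts to the graded module $\Psi=\bigoplus\Phi_i$ on the first half, together with the counterclockwise monodromy $\mu$ in the $t$-plane. The only condition is that the flags at the two ends of the second half be opposite. These flags are $\mu(\bigoplus_{j\le i}\Phi_j)$ and $\bigoplus_{j>i}\Phi_j$. So the condition is that the leading principal block submatrices of $\mu$ be invertible.

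A sheaf amounts to the same graded module, together with invertible local monodromies $\mu_i=1+Ce_i$. Here $e_i$ is the projector on $\Phi_i$ and $C$ is a block matrix. One has $\mu=\mu_1\cdots\mu_m$. Write $C=C_++C_-$, where $C_+$ is the strictly upper triangular part. Then $\mu e_i=e_i+\mu C_+e_i+C_-e_i$, that is
$$\mu=(1+C_-)(1-C_+)^{-1}.$$
By Gaussian elimination, $C\mapsto\mu$ is a bijection onto the matrices satisfying the condition above. A graded map intertwines the $C$'s if and only if it intertwines the $\mu$'s. Finally, exactness on either side is exactness on each $\Phi_i$.
\end{proof}

Taking $Q=\{0\}$, we obtain a commutative algebra $\sA_N$ in $\sE(\Spec\C)$ such that $\Lap(\sA_N)$ is the direct image of $\Lambda$ under the covering $\sigma\mapsto\tau=\sigma^N$ of the circle. The group $\Z/N$ acts on it, and
\begin{equation}\label{galois}
\sA_N*\sA_N\cong\prod_{\Z/N}\sA_N,\qquad H(\sA_N)=\Lambda.
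\end{equation}
All this extends to $V$ when $p\nmid N$. By \eqref{galois}, the tensor product over $\sA_N$ of two $\sA_N$-modules is a direct summand of $F*F'$. We denote it by $F\circ F'$.

\section{Models}

Let $X'\to X$ be \'etale, let $U'$ be the inverse image of $U$, and let $L$ have rank $r$. Let $F$ be an $\sA_N$-module in $\sE(U')$, of generic rank $Nr$, with an isomorphism $H(F)\cong L$. Then $\Lap(F)$, with its filtration, is the direct image of a local system of rank $r$ on the covering $\sigma^N=\tau$. Its invariants along the circle are $L$, so it is the pullback of $L$. We obtain filtrations $L^{\le\rho}_{x,\sigma}$ of $L_x$.

\begin{defn}
Let $M$ be a Stokes structure on $L$, not necessarily good on $X$. We call $F$ a \emph{model} of $M$, of level $N$, if near each point of $\tilde X'\times S^1$ there is a splitting with
\begin{equation}\label{model}
L^{\le\rho}_{x,\sigma}=\bigoplus_{\re\sigma^Nq(x)\le\rho}L_q,
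\end{equation}
and the splittings at $\sigma=1$ define $M$. If $X'$ is \'etale over $X_V$, a model is an $\sA_N$-module in $\sE(U')$, with $H(F)\cong L$, which is a model over $\C$.
\end{defn}

By lemma \ref{tensor}, $F\circ F'$ is a model of $M\otimes M'$. Models can be pulled back and reduced modulo powers of $\varpi$. The level can be raised to a multiple $N'$ by forming $F\circ\sA_{N'}$.

Write $j$ for $U'\to X'$ and its base changes, and put
\begin{equation}\label{CD}
\sC(F)=R\pi_!Rj_*F,\qquad \sD(F)=\mathcal H^1\sC(F).
\end{equation}
There is a natural map $\sD(F)\to j_*H(F)=j_*L$. The next lemma expresses moderate growth without reference to the complex topology.

\begin{lem}\label{moderate}
For a model over $\C$, $\sD(F)$ is the subsheaf of moderate sections of $j_*L$.
\end{lem}
\begin{proof}
We have $R\pi_*Rj_*F=0$. So $\sC(F)[1]$ is the restriction to $X'\times\{\infty\}$ of the derived direct image of $F$ on $X'\times\P^1$. By the comparison theorem, $\sD(F)_y$ consists of the sections of $F$ on sets $(W\cap U')\times\{|t|>\rho\}$, with $W$ a neighborhood of $y$. Such a section is determined by its germ $\xi\in L(W\cap U')$ at $t=\infty$. The region $|t|>\rho$ is the union of the half planes in \eqref{lap}. Thus $\xi$ occurs if and only if, for some $W$ and $\rho$,
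\begin{equation}\label{bound}
\xi\in L^{\le\rho}_{x,\sigma}\qquad\text{for all }x\in W\cap U'\text{ and all }\sigma.
\end{equation}
For $\sigma=1$ this says that $\xi$ is moderate.

Conversely, let $\xi$ be moderate. Finitely many splittings \eqref{model} cover $T_y\times S^1$. Adjoin $0$ to their exponents. Pass to a Kummer covering, and blow up over $D$ so that the fractional ideals $(1,q-q')$ become invertible, with normal crossings. At each point $y''$ over $y$, the exponents taken modulo regular functions now form a good set. The splittings define an object of $\Fil(T_{y''}\times\R)$, where $\sigma=e^{i\phi/N}$, and $\xi$ is a morphism to it at $\phi=0$. By lemma \ref{rot} it is a morphism for all $\phi$. So \eqref{bound} holds near each point of $T_{y''}\times S^1$, and we conclude by compactness.
\end{proof}

\begin{prop}\label{local}
\begin{enumerate}
\item[(a)] Let $Q\subset\A^1_{U'}$ be finite \'etale, with differences locally of the form \eqref{good}, $m=0$ being allowed. An $\sA_N$-module $F$ as above which is adapted to $Q$ is a model of a good Stokes structure on $L$.
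\item[(b)] Let $M$ be good with period $N$, and indexed near $y$ by a set $Q$, good at $y$. On an \'etale neighborhood of $y$, $M$ has a model of level $N$ adapted to $Q$. Its germ at $y$ is unique.
\end{enumerate}
\end{prop}
\begin{proof}
(a) By proposition \ref{equiv}, $\Lap(F)$ is an object of $\Fil$. A filtered idempotent is locally conjugate to a graded one, since the filtered matrices with zero diagonal blocks form a nilpotent ideal. So $L$ is an object of $\Fil(U'(\C)\times S^1)$ on the $\sigma$-circle. Lemma \ref{const}, applied to this circle, extends it to $\tilde X'\times S^1$. Its charts are the required splittings.

(b) Lemma \ref{rot} gives an object on $\tilde W\times\R$, which descends to $\tilde W\times\R/2\pi N\Z$. Restrict it to $W\cap U$ and take its direct image on the $\tau$-circle. By proposition \ref{equiv} this is $\Lap(F)$ for a sheaf $F$ on $(W\cap U)\times\C$, adapted to $Q$. By lemma \ref{tensor} and full faithfulness, $F$ is an $\sA_N$-module. Each step was an equivalence, which gives uniqueness.

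The sheaf $F$ consists of local systems with finite monodromy on $Q$ and on its complement, and a gluing map. Apply the comparison theorem for direct images \cite[XVI 4.1]{SGA4}, in degrees $0$ and $1$ and with finite groups as coefficients, to the maps from these two schemes to $X$. It shows that $F$, its module structure and the isomorphism $H(F)\cong L$ come from an \'etale neighborhood $X'$ of $y$. By (a), $F$ is a model of a good Stokes structure, which agrees with $M$ near $y$. Shrink $X'$ so that each stratum is connected and has $y$ in its closure. Then the two agree on $X'$ by lemma \ref{rigid}.
\end{proof}

\begin{proof}[Proof of theorem \ref{conj}]
The algebra $\sA_N^\gamma$ satisfies \eqref{galois}. The ring $\Lambda$ is strictly henselian, so $\Lap(\sA_N^\gamma)$ is the algebra of functions on a connected covering of degree $N$ of the circle. Hence $\sA_N^\gamma\cong\sA_N$. The sets of such isomorphisms are finite, so we may choose them compatibly for all $N$ and $n$.

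Cover $X$ by adapted models $F$ of $M/\varpi^n$. By proposition \ref{local}(a), each $F^\gamma$ is a model of a good Stokes structure on $L^\gamma/\varpi^n$. If $F''$ is an adapted model of the dual of $M/\varpi^n$, of the same level, then the identity tensor lies in $\sD(F\circ F'')$ by lemma \ref{moderate}. This condition is preserved by $\gamma$. So the identity is a morphism from the dual of the structure defined by $F''^\gamma$ to the structure defined by $F^\gamma$. The two have the same exponents with the same multiplicities, so they are equal, by comparing lengths. Thus the structures defined by the various $F^\gamma$ glue. The same argument shows that morphisms, tensor products and reduction of coefficients are respected.

On each torus, the structures for varying $n$ give an $\oo$-point of the scheme in lemma \ref{period}. It extends over a polydisc by lemma \ref{rot}, and has the given reductions there by lemma \ref{rigid}. This defines the functor, and $\gamma^{-1}$ gives its inverse.
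\end{proof}

Any one model extends to $V$ for almost all $v$. We need, however, a set of places which works for all $n$ at once.

\begin{defn}
Let $M$ be a Stokes structure on $X$ with coefficients in $\oo$. A \emph{system of models} gives, for almost all $v$, for all $n$ and all closed points $z\in X_k$, a model $F$ of $M/\varpi^n$ on an \'etale neighborhood of $z$ in $X_V$. The levels must have the form $N_1\ell^{a_n}$, independent of $v$ and $z$. Moreover there must be finitely many $G_\alpha\in\sE(U_\alpha)$, with coefficients in $\overline{\F}_\ell$ and with $X_\alpha$ \'etale over $X$, such that each $F/\varpi$ is a direct summand of a successive extension of pullbacks of the $G_{\alpha,V}$.
\end{defn}

Note that $\sA_{N\ell^a}/\varpi$ is a successive extension of copies of $\sA_N/\varpi$. So we may raise the levels of two systems until they agree. Their product is then a system for $M\otimes M'$, with finite list $G_\alpha*G'_\beta$. Systems can also be pulled back.

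Write $X_{(z)}$ for the strict henselization of $X_V$ at $z$, and $U_{(z)}$ for the inverse image of $U$ in it.

\begin{prop}\label{system}
A good $M$ has a system of models, adapted to finitely many good sets $Q_\alpha$.
\end{prop}
\begin{proof}
Take the periods $N_n$ of lemma \ref{period}. Let $G_\alpha$ be a model of $M/\varpi$ of level $N_1$, given by proposition \ref{local}(b), on $X_\alpha$ and adapted to $Q_\alpha$. Let $\sK_\alpha$ be the derived direct image of $R\mathcal Hom(G_\alpha,G_\alpha)$ on $X_\alpha$. By noetherian induction, we can find finitely many of these, with smooth locally closed $Z_\alpha\subset X_\alpha$ whose images cover $X$, such that $Z_\alpha$ lies in one stratum, $Q_\alpha$ is good at each of its points, and $\sK_\alpha$ has lisse cohomology on it. For almost all $v$ these data extend to $V$ with the same properties, and $\sK_\alpha$ is ULA over $V$ \cite[2.13]{Fin}.

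Given $z$, choose a point over it in some $Z_\alpha(k)$, and lift this to $y\in Z_\alpha(V)\subset Z_\alpha(\C)$. Then
$$R\Gamma(X_{(z),\C},\sK_\alpha)=(\sK_\alpha)_z=(\sK_\alpha)_y.$$
So restriction from $X_{(z),\C}$ to the germ at $y$ is bijective on all groups $\operatorname{Ext}^i(G_\alpha,G_\alpha)$. This remains true for $\operatorname{Ext}$ over $\Lambda$, as one sees by resolving the residue field. Hence restriction is an equivalence on $\Lambda$-sheaves which are successive extensions of copies of $G_\alpha$.

Let $F$ be the germ at $y$ of the model of $M/\varpi^n$ of level $N_n$ adapted to $Q_\alpha$. By uniqueness $F/\varpi=G_\alpha\circ(\sA_{N_n}/\varpi)$, so $F$ is such a successive extension. It therefore extends over $X_{(z),\C}$. So does its module structure, since $\sA_{N_n}*F$ is again such an extension by \eqref{galois}. Apply $RJ_*$. By \eqref{ext} we obtain an $\sA_{N_n}$-module on an \'etale neighborhood $X'$ of $z$ in $X_V$, which is a successive extension of copies of $G_{\alpha,V}$. In particular it is adapted to $Q_\alpha$, and it lies in $\sE(U')$.

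By Abhyankar's lemma the local fundamental group of $U$ at $y$ maps onto $\pi_1(U_{(z)})$. So the isomorphism $H(F)\cong L/\varpi^n$ extends too. Finally, shrink $X'$ so that each nonempty intersection of components of $D$ is connected and contains $z$. These intersections are smooth over $V$, so their complex fibres are connected, and they contain $y$. By proposition \ref{local}(a) and lemma \ref{rigid}, $F$ is a model of $M/\varpi^n$ on $X'$.
\end{proof}

The sheaf $L$ is tame, so it has the same sections on $U_{(z)}$ as on the fibres of $U_{(z)}$ over $\C$ and over $k$. Define $\sC(F_k)$ and $\sD(F_k)$ by \eqref{CD} over $k$.

\begin{lem}\label{spec}
Given a system, the following holds for almost all $v$. Let $F$ be one of its models, on $X'$, and let $z$ be any closed point of $X'_k$. A section of $L/\varpi^n$ on $U_{(z)}$ lies in $\sD(F_k)_z$ if and only if it is moderate on the complex fibre of some \'etale neighborhood of $z$.
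\end{lem}
\begin{proof}
Consider the natural maps
$$R\Gamma(X_{(z),\C},\sC(F_\C))\longleftarrow\sC(F)_z\longrightarrow\sC(F_k)_z.$$
For each $G_\alpha$ they are isomorphisms at all $z$, for almost all $v$, by Deligne's theorems on generic base change and generic local acyclicity \cite[1.9, 2.13]{Fin}. This property passes to extensions and direct summands. So it holds for $F/\varpi$, and then for $F$. Take cohomology in degree $1$, the lowest which occurs, and apply lemma \ref{moderate}.
\end{proof}

\section{The Fourier Transform}

Fix $v$. For $F\in\sE(U')$ over $V$, put
$$\hat F=R^1\mathrm{pr}_!\big(F_k\otimes\sL_\psi(\tau t)\big),$$
a sheaf on $U'_k\times\A^1_\tau$. Its restriction to $\tau=0$ is $H(F)_k$. For $\tau\ne0$, the sheaf $F_k\otimes\sL_\psi(\tau t)$ has all slopes $1$ at $t=\infty$. So the other $R^i\mathrm{pr}_!$ vanish there, and by the Deligne-Laumon theorem \cite{L1} $\hat F$ is lisse there. It is flat, and its rank is the generic rank of $F$.

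The map $Ra_!\to Ra_*$ gives a product $\hat F\otimes\hat F'\to\widehat{F*F'}$ on the whole $\tau$-line. At $\tau=0$ it is the product on $H$. For $\tau\neq0$ it is an isomorphism by lemma \ref{conv}, since $R\Gamma_c(\A^1,\sL_\psi)=0$.

\begin{lem}\label{four}
The direct image of $\hat F$ from $U'_k\times\G_m$ to $X'_k\times\A^1$ restricts to $\sD(F_k)$ on $\tau=0$. Over $U'_k$, this direct image is $\hat F$.
\end{lem}
\begin{proof}
Let $\sK=R\mathrm{pr}_!(Rj_*F_k\otimes\sL_\psi(\tau t))$, on $X'_k\times\A^1$. Its restriction to $\tau=0$ is $\sC(F_k)$. The Fourier transform is unchanged if $R\mathrm{pr}_!$ is replaced by $R\mathrm{pr}_*$ \cite[2.4]{KL}. This has two consequences. First, $\sK=Rj_*j^*\sK$. Second, if $i$ is the inclusion of $\tau=0$, then $i^!\sK$ is a shift and twist of $R\pi_*Rj_*F_k=0$. So $\sK$ is the derived direct image of its restriction to $U'_k\times\G_m$, which is $\hat F[-1]$. Now take $\mathcal H^1$.
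\end{proof}

By \eqref{galois}, and since $\Lambda$ is strictly henselian, the algebra $\hat\sA_N$ on $\G_m$ is the direct image of $\Lambda$ from a $\Z/N$-torsor. By lemma \ref{four} its inertia invariants at $0$ are $H(\sA_N)=\Lambda$. So the torsor is totally ramified, and is the Kummer covering $\sigma^N=\tau$. These coverings are independent of $n$ and form a tower. We fix compatible coordinates $\sigma$ on them, and compatible values $\sigma\in\bar K$.

For a closed point $z\in X_k$, let $Y_z$ be the inverse image of $U_k$ in the henselization of $X_k\times\A^1_\sigma$ at $(z,0)$. Define $\hat Y_z$ in the same way from the completion. Both are connected, and both meet $\sigma=0$.

\begin{prop}\label{natural}
A model $F$ on $X'\to X_V$ defines a lisse sheaf $F^\natural$ on $U'_k\times\A^1_\sigma$ whose restriction to $\sigma=0$ is $L_v$. This is compatible with $\circ$, with pullback, and with change of level and of coefficients. A section of $L_v$ on $U_{(z),k}$ extends to a section of $F^\natural$ on $Y_z$ if and only if it lies in $\sD(F_k)_z$.
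\end{prop}
\begin{proof}
For $\tau\ne0$, $\hat F$ is a module over $\hat\sA_N$. So it is the direct image of a lisse sheaf of rank $r$ on $\sigma\neq0$. Let $F^\natural$ be the direct image of the latter on $U'_k\times\A^1_\sigma$. By lemma \ref{four}, its restriction to $\sigma=0$ is $H(F)_k=L_v$. This is free of rank $r$, so inertia along $\sigma=0$ acts trivially, and $F^\natural$ is lisse. The product on the $\hat F$ gives $F^\natural\otimes F'^\natural\cong(F\circ F')^\natural$, which is the identity on $\sigma=0$. The other compatibilities are obtained in the same way, and the last assertion is lemma \ref{four}.
\end{proof}

\begin{lem}\label{glue}
Let $X_\beta\to X_k$ be a finite \'etale open covering, that is, a finite and jointly surjective family of \'etale maps. Let $\sF_\beta$ be lisse $\Lambda$-sheaves on $U_\beta\times\A^1_\sigma$ which restrict to $L_v$ on $\sigma=0$. Suppose that on each $Y_z$ the identity of $L_v$ extends to an isomorphism between any two of them. Then $L_v$ extends to a lisse sheaf $\sF$ on $U_k\times\Spec k[[\sigma]]$ which agrees with the $\sF_\beta$ on the $\hat Y_z$. A global section of $L_v$ extends to $\sF$ if and only if it extends to $\sF_\beta$ on each $Y_z$.
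\end{lem}
\begin{proof}
Choose a finite subring $\Lambda_0\subset\Lambda$ over which $L_v$ and the $\sF_\beta$ are defined, and put $\Gamma=GL_r(\Lambda_0)$. Let $P_\beta$ be the normalization of $X_\beta\times\A^1$ in the $\Gamma$-torsor of frames of $\sF_\beta$. The given isomorphisms spread to \'etale neighborhoods of the points $(z,0)$, and extend to the normalizations. They are unique, so they satisfy the cocycle condition. Hence the $P_\beta$ descend modulo each power of $\sigma$, and define a finite scheme over the formal completion of $X_k\times\A^1$. By Grothendieck's existence theorem this comes from a finite scheme $P$ over $X_k\times\Spec k[[\sigma]]$, with an action of $\Gamma$. Every point of the base specializes to some $(z,0)$, and $P$ agrees with $P_\beta$ over the complete local ring there. So $P$ is a torsor away from $D$, and it defines $\sF$.

A section of $\sF$ is an equivariant locally constant function $P\to\Lambda^r$, and so is given by idempotents. Sections on the $Y_z$ which extend a given section of $L_v$ give compatible idempotents on the formal scheme. These algebraize. Conversely, a section on $\hat Y_z$ comes from $Y_z$, because the completion of an excellent normal local ring is a domain.
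\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Choose $X$ on which $M$ is good. By proposition \ref{system}, there are systems of models for $M$ and $M^\vee$, which we take to have the same levels. Let $F$ and $F''$ be members of the two systems defined at $z$, for the same $n$. The identity tensor in $L\otimes L^\vee$ is moderate. Apply lemma \ref{spec} and proposition \ref{natural} to $F\circ F''$. For almost all $v$, independently of $n$ and $z$, the tensor extends to a map
\begin{equation}\label{compare}
(F''^\natural)^\vee\longrightarrow F^\natural\qquad\text{on }Y_z.
\end{equation}
This is the identity on $\sigma=0$, hence an isomorphism. So on $Y_z$ the sheaf $F^\natural$ does not depend on $F$. Finitely many of the neighborhoods cover $X_k$, and lemma \ref{glue} gives a deformation of $L_v/\varpi^n$ on $U_S$.

By \eqref{compare} and the last assertion of lemma \ref{glue}, two systems for $M$ give the same deformations, for almost all $v$ and all $n$. Reducing the models of $M/\varpi^{n+1}$ modulo $\varpi^n$ gives a second system. So the deformations are compatible as $n$ varies, and they define $M_v$. Pullbacks and products of systems are systems. It follows that $M_v$ does not depend on $X$, and, with \eqref{compare}, that (ii) holds.

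For (iii), take $L$ on the complement of the graph $t=g$, extended by zero. This is a model of level $1$ on all of $X$, and its Fourier transform is $L_v\otimes\sL_\psi(\tau g)$.

For (i), it suffices by (ii) to consider sections. A section of $M_v/\varpi^n$ on $U_{\bar K}$ extends to the normal scheme $U_S$. It is determined by its restriction to $U_k$. So it is fixed by the automorphisms of $\bar K/k((\sigma))$, and is defined over $k[[\sigma]]$. By lemma \ref{glue}, proposition \ref{natural} and lemma \ref{spec}, a section of $L/\varpi^n$ extends in this way if and only if it is moderate on the complex fibre of an \'etale neighborhood of every $z$. These fibres cover $X$, because $X(\C)=X(V)$. This proves (i).

It remains to prove (iv). Take a general point $z$ of $Z_k$, and the model $F$ at $z$ from proposition \ref{system}, adapted to $Q$. On the Kummer covering, $Q$ consists of functions whose differences have poles along $Z$. We may assume the orders of these poles are prime to $p$. Then the $\sL_\psi(\tau q)$ are distinct characters of wild inertia. We may also assume that the monodromy of $F$ has order prime to $p$ for all $n$.

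Let $\Sigma$ be the strict henselization of $X'_k\times\G_m$ at the generic point of $Z_k\times\G_m$, with closed point $s$ and generic point $\eta$. Fix $q\in Q$, and use the coordinate $u=t-q$ on $\A^1_\Sigma$. The other elements of $Q$ specialize to $u=\infty$. Near the closed fibre $\A^1_s$, the sheaf $F$ is therefore tame along a divisor with normal crossings. Its nearby cycles form a sheaf $\sG$ on $\A^1_s$, lisse and tame on $\G_m$, on which inertia acts tamely. The quotient of $\sG$ by the constant sheaf with value $\sG_0$ is the extension by zero of a local system on $\G_m$. This local system is the module $\Phi_q$ of \eqref{split}, with its monodromy about $u=0$ and about $Z$. Writing $\sL=\sL_\psi(\tau u)$, we have maps
\begin{multline*}
H^1_c(\A^1_s,\sG\otimes\sL)\to H^1_c(\A^1_{\bar\eta},F\otimes\sL)\\
\to H^1(\A^1_{\bar\eta},F\otimes\sL)\to H^1(\A^1_s,\sG\otimes\sL),
\end{multline*}
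which commute with inertia. The composite is the natural map, and it is bijective because $\sG\otimes\sL$ is totally wild at infinity. So
\begin{equation}\label{summand}
\sL_\psi(\tau q)\otimes H^1_c(\G_m,\Phi_q\otimes\sL)
\end{equation}
is a direct summand of $\hat F_{\bar\eta}$.

Let $\Delta$ be a cyclic group of order prime to $p$ through which the monodromy of $\Phi_q$ on $\G_m$ factors. Then $H^1_c(\G_m,\Lambda[\Delta]\otimes\sL)$ is projective of rank one over the artinian ring $\Lambda[\Delta]$, hence free. So the second factor in \eqref{summand} is isomorphic to $\Phi_q$, with its monodromy about $Z$. The summands \eqref{summand} have distinct wild characters, and their ranks add up to that of $\hat F$. Hence their sum is $\hat F_{\bar\eta}$.

Now $\hat F_{\bar\eta}$ is the sum of $N$ conjugate stalks of $F^\natural$. So $F^\natural$ has the form stated in (iv), with
$$\sT_q^{\oplus N}\cong\Phi_q\cong(\gr_qL/\varpi^n)^{\oplus N}.$$
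By Krull-Schmidt, $\sT_q\cong\gr_qL/\varpi^n$. The same then holds for $M_v/\varpi^n$. Indeed it agrees with $F^\natural$ on $\hat Y_z$, and completion, being a regular morphism, is surjective on the inertia groups along $Z$. Finally, two automorphisms of a lattice which are conjugate modulo every $\varpi^n$ are conjugate, by the Mittag-Leffler property for modules of finite length. This proves (iv).
\end{proof}

\begin{remark}
The parameter $\tau$ corresponds to the rescaling of exponents. If the action of $\sA_N$ on a model of $M$ is twisted by a suitable generator of $\Z/N$, one obtains a model of $M_{2\pi}$. The effect on $F^\natural$ is a deck transformation of $\sigma^N=\tau$. Thus rotation of Stokes structures becomes conjugation by a generator of the tame Galois group of $K$.
\end{remark}

\section{Curves}

In this section $U$ is an affine curve. By theorem \ref{main}(iv), for almost all $v$ the slopes of $M_v$ at each point of $D$ are the slopes of the connection. In particular the Swan conductors are the irregularities.

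Let $L_{\le0}$ be the sheaf of moderate sections on $\tilde X$, and put $H^i(U,M)=H^i(\tilde X,L_{\le0})\otimes E$. After an embedding $E\subset\C$, this gives the algebraic de Rham cohomology of the connection \cite{Ma}. Its determinant is the line studied in \cite{BE}.

\begin{cor}
For almost all $v$, one has $H^i(U,M)\cong H^i(U_{\bar K},M_v)\otimes E$ for all $i$.
\end{cor}
\begin{proof}
For $i=0$ this is theorem \ref{main}(i), and for $i\ge2$ both sides vanish. Deligne's index formula \cite[II 6.21]{De} and the Grothendieck-Ogg-Shafarevich formula give the same Euler characteristic. So the two groups $H^1$ have the same dimension $h$. Choose $h$ classes in $H^1(\tilde X,L_{\le0})$ which form a basis over $E$. They define an extension $0\to M\to M'\to\oo^h\to0$ of Stokes structures with $H^0(M')=H^0(M)$. For almost all $v$ we have $H^0(M'_v)=H^0(M_v)$. So the $h$ classes defined by $M'_v$ are independent, and form a basis.
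\end{proof}

Fix $b\in U(\C)$. Let $G\subset GL(L_b\otimes\bar E)$ be the Tannakian group of $M\otimes\bar E$. Under an isomorphism $\bar E\cong\C$ it is the differential Galois group. For almost all $v$, the point $b$ gives a section of $U_S$, and the stalk of $M_v$ there is $L_b$. Let $G_v$ be the Zariski closure of the image of $\pi_1(U_{\bar K},b)$.

\begin{thm}\label{group}
If the identity component $G^0$ is semisimple, then $G_v=G$ for almost all $v$.
\end{thm}
\begin{proof}
The group $G$ is reductive, so it is the stabilizer of finitely many tensors, and each of its representations is a summand of a sum of tensor constructions on $M$. By theorem \ref{main}(i) and (ii), for almost all $v$ we have $G_v\subset G$, and the two groups have the same invariants in any given representation. In particular $G_v$ maps onto $G/G^0$.

We claim that in a given representation they also have the same stable subspaces, for almost all $v$. Taking exterior powers, it suffices to consider a rank one subsheaf $\sG\subset M'_v\otimes\bar E$ on $U_{\bar K}$, where $M'$ is a fixed sum of tensor constructions. It extends to $U_S$. Its closed fibre is a character $\chi$ which occurs in the local system of $M'$. By (iv), at each point of $D$ it is $\sL_\psi(\tau q)$ times a tame character, for some exponent $q$ of $M'$. This $q$ is invariant under the group of the Kummer covering, since distinct exponents give distinct wild characters.

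The character $\chi$ and the exponents $q$ define a Stokes structure $M''$ of rank one, over a finite extension of $\oo$. There are only finitely many possibilities for $M''$, so we may assume that theorem \ref{main} applies to all of them. The sheaf $\sG\otimes (M''_v)^\vee$ on $U_S$ is tame along $D$ and has trivial closed fibre, so it is trivial \cite[XIII]{SGA1}. By (i), our line comes from a morphism $M''\to M'\otimes\bar E$, and is stable under $G$. This proves the claim.

Apply the claim to the adjoint representation. We find that $G_v^0$ is normal in $G$, so it is one of finitely many subgroups $G'$. Suppose $G'\neq G^0$. By Jordan's theorem, the finite subgroup $G_v/G'$ of $G/G'$ has an abelian subgroup of index at most some constant $c$, independent of $v$. Its irreducible representations then have dimension at most $c$. But $G/G'$ has an irreducible representation of dimension greater than $c$, and by the claim this stays irreducible under $G_v$ for almost all $v$. So $G_v^0=G^0$.
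\end{proof}

One can dispense with $\tau$ at the price of a choice.

\begin{cor}
For almost all $v$ there is a lisse $\oo$-sheaf on $U_k$ itself with the same monodromy group and the same slopes as $M_v|_{U_{\bar K}}$. In particular, a semisimple differential Galois group on $U$ is, for almost all $\ell$ and all $p$ large compared with $\ell$, the monodromy group of an $\ell$-adic sheaf on a reduction of $U$ over $\overline{\F}_p$, with the slopes of the connection.
\end{cor}
\begin{proof}
Let $P\to U_{\bar K}$ be the connected Galois covering defined by $M_v/\varpi$. Spread it out over an integral $k$-scheme of finite type. We may assume $P$ is the complement of disjoint sections in a smooth proper curve, and that the ramification filtrations are constant. The representation $M_v$ factors through the extension of the Galois group by the maximal pro-$\ell$ quotient of $\pi_1(P)$. This extension is the same for all geometric fibres \cite[XIII]{SGA1}. So we get a sheaf with the same monodromy on any closed fibre. Its slopes depend only on the reduction modulo $\varpi$, and so are unchanged.
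\end{proof}

\begin{remark}
Take for $M$ the Bessel connection on $\G_m$, with nontrivial unipotent monodromy at $0$ and exponents $\pm2\sqrt x$ at $\infty$. By theorem \ref{main}(iv), $M_v$ has the local monodromy of the Kloosterman sheaf $\mathrm{Kl}_2(\tau^2x)$. By rigidity \cite{K1}, the two are isomorphic over $\bar E$. The monodromy of $\mathrm{Kl}_2(\tau^2x)$ about $\tau=0$ is unipotent of infinite order. This illustrates why the powers of $\ell$ in lemma \ref{period} are needed, and why $M_v$ is defined on $U_S$ rather than over a finite extension of $k[[\tau]]$.
\end{remark}

\end{document}
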